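\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mathtools}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BA}{\mathbb A}
\newcommand{\BH}{\mathbb H}
\newcommand{\BL}{\mathbb L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\ct}{\check{\mathfrak t}}
\newcommand{\cG}{\check G}
\newcommand{\CD}{\mathcal D}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
\newcommand{\CS}{\mathcal S}
\newcommand{\CW}{\mathcal W}
\newcommand{\sO}{\mathscr O}
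\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\oGr}{\overline{\mathrm{Gr}}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IO}{I\Omega}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Mod}{\textnormal{-Mod}}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Rem}[Def]{Remark}
\numberwithin{equation}{section}

\title{Cotangent Yangians, 't Hooft Lines, and Langlands Duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a geometric Satake equivalence whose output is a cotangent Yangian. For a simple group $G$, we consider equivariant coherent sheaves on the affine Grassmannian of the supergroup $G\ltimes\Pi\fg$. The intermediate extensions of the structure sheaves of the orbits generate, under extensions, a non-semisimple abelian monoidal category. We identify it with the category of graded modules over the Abedin--Niu Yangian of $T^*(\cg\ltimes\Pi\cg)$, where $\cg$ is the Langlands dual Lie algebra, and we identify its factorization structure with the spectral $R$-matrix. This establishes the S-duality conjectured by Bezrukavnikov--Finkelberg--Mirkovi\'c and Cautis--Williams between magnetic and electric line operators, including all their extensions. The semisimple part of the equivalence is the coherent Satake conjecture of Cautis--Williams, previously known in type A.
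\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Abedin and Niu \cite{AN24,AN25} attach to a Lie superalgebra $\fh$ a Hopf algebra $Y(T^*\fh)$, the cotangent Yangian, together with a spectral $R$-matrix $R(z)$. Its modules are the equivariant coherent sheaves on the affine Grassmannian of $\fh$ that are supported at the base point. By design, it does not see the other orbits. We show that for $\fh=\fg\ltimes\Pi\fg$ the structure sheaves of the other orbits are governed by a cotangent Yangian too, namely that of the Langlands dual group.

Let $G$ be a connected complex reductive group with dual group $\cG$. Let $\CO=\C[\![t]\!]$, $\CK=\C(\!(t)\!)$ and $\Gr=G(\CK)/G(\CO)$. For an odd variable $\theta$ we write $X^\theta=\mathrm{Maps}(\mathrm{Spec}\,\C[\theta],X)$. Thus $G^\theta=G\ltimes\Pi\fg$, and $\Gr^\theta$ is the affine Grassmannian of $G^\theta$. We denote by $\CD_G$ the derived category of coherent sheaves on
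\be
G(\CO)^\theta\backslash G(\CK)^\theta/G(\CO)^\theta,
\ee
graded by the rescalings of $t$ and $\theta$. It is monoidal under convolution. For a dominant coweight $\lambda$, the \emph{'t Hooft line} $\CS_\lambda\in\CD_G$ is the intermediate extension of the structure sheaf of the orbit $\Gr_\lambda^\theta$. Let $V_\lambda$ be the irreducible $\cG$-module of highest weight $\lambda$.

\begin{Thm}[Section \ref{subsec:semisimple}]\label{Thm:semisimple}
The finite direct sums of the objects $\CS_\lambda$ form a full monoidal subcategory $\CS\subset\CD_G$. Factorization makes it symmetric, and there is a symmetric monoidal equivalence $\CS\simeq\Rep(\cG)$ taking $\CS_\lambda$ to $V_\lambda$.
\end{Thm}

Unlike their constructible counterparts, the $\CS_\lambda$ have non-trivial extensions. Let $\CM_G\subset\CD_G$ be the category of all iterated extensions of their grading shifts. Suppose now that $G$ is simple. Let $Y$ be the cotangent Yangian of $\fd=T^*(\cg\ltimes\Pi\cg)$, and let $Y\Mod_{\cG}$ be the category of its finite-dimensional bigraded modules on which $\cg$ integrates to $\cG$. Our main result is the following.

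\begin{Thm}[Section \ref{sec:equivalence}]\label{Thm:main}
Let $G$ be a simple group of any Dynkin and isogeny type.
\begin{enumerate}
\item The category $\CM_G$ is abelian and closed under convolution, and there is a monoidal equivalence
\be
\Psi\colon\CM_G\xrightarrow{\ \sim\ }Y\Mod_{\cG},\qquad \Psi(\CS_\lambda)=V_\lambda .
\ee
\item The functor $\Psi$ takes the meromorphic braiding defined by the Beilinson--Drinfeld Grassmannian of $G^\theta$ to the spectral $R$-matrix $R(z)$ of $Y$.
\end{enumerate}
\end{Thm}

Let $\CW_{\cG}\subset\CD_{\cG}$ be the category of sheaves supported at the base point. These are the iterated extensions of \emph{Wilson lines}. The Yangian is constructed so that $\CW_{\cG}\simeq Y\Mod_{\cG}$; see \cite[Section 1.1]{AN24} and \cite[Section 2.1]{AN25}. The theorem can therefore be stated without mentioning $Y$.

\begin{Cor}\label{Cor:Sduality}
There is an equivalence of abelian monoidal categories $\CM_G\simeq\CW_{\cG}$. It takes the 't Hooft line of charge $\lambda$ for $G$ to the Wilson line of charge $\lambda$ for $\cG$.
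\end{Cor}

The proof has three steps. First, Hodge theory on symplectic slices shows that the $\CS_\lambda$ have the fusion rules of $\cG$. Second, we move 't Hooft lines along a superspace with coordinates $(z,\eta_1,\eta_2)$. Their braiding is then exactly
\be
1+C\,\frac{\eta_1\eta_2}{z},
\ee
where $C$ is the Casimir tensor of $\cg$. We show that $Y$ is the RTT algebra of this matrix, which produces $\Psi$. Third, we bound the extensions along a single regular orbit. The bound equals the number of Cartan generators of $Y$ in each degree, and this forces $\Psi$ to be an equivalence.

\subsection{Motivation: S-duality for line operators}

The cotangent Yangian of $\fg\ltimes V[-1]$ describes the perturbative line operators in the holomorphic-topological twist of the 4d $\CN=2$ gauge theory with matter $T^*V$ \cite{AN24,AN25}. The full category of line operators was defined by Cautis and Williams \cite{CW23} as a category $\mathcal{KP}_{G,V}$ of Koszul-perverse coherent sheaves on the space $\CR_{G,V}$ of \cite{BFN18}. For $V=\fg$ the theory has $\CN=4$ supersymmetry, and $\CD_G$ is a regraded form of the equivariant derived category of $\CR_{G,\fg}$; see Remark \ref{Rem:dictionary}.

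Extending a conjecture of Bezrukavnikov, Finkelberg and Mirkovi\'c \cite[Section 7.9]{BFM05}, Cautis and Williams conjecture a monoidal equivalence $\mathcal{KP}_{\cG,\cg}\simeq\mathcal{KP}_{G,\fg}$ that exchanges electric and magnetic charges \cite[Section 1.4]{CW23}. They state one consequence as a separate conjecture: there should be a monoidal functor $\Rep(\cG)\to\mathcal{KP}_{G,\fg}$ taking irreducible representations to the simple magnetic objects. Liang \cite{Lia26} proved this second conjecture in type A. That is the closest earlier work.

Theorem \ref{Thm:semisimple} proves the second conjecture in all types. Corollary \ref{Cor:Sduality} proves the first on the entire Serre subcategory generated by the Wilson lines of $\cG$. Thus coherent sheaves for $G$ recover not only $\cG$, but also the action of $\cG(\CO)^\theta$ on the formal affine Grassmannian of $\cG^\theta$. The $R$-matrices entering the qKZ equations of \cite{AN25} for $\fd$ become braidings of 't Hooft lines. We do not construct the equivalence on objects that carry both kinds of charge, so the first conjecture is not settled in full.

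Several ideas are borrowed. The relation between 't Hooft lines and Hodge modules goes back to \cite{BFM05}. A Hodge-theoretic description of coherent intermediate extensions, due to Xin, is used in \cite{Lia26}. Proposition \ref{Prop:Hodge} is a statement of that kind, with a proof that needs no symplectic resolution. The meromorphic braiding is that of \cite{CW19,CW23}, and the fusion argument in Section \ref{subsec:semisimple} follows \cite{MV07}. Recovering a quantum group from a geometric $R$-matrix is the method of \cite{FRT90,MO19}.

\section{The cotangent Yangian for adjoint matter}\label{sec:yangian}

This section is algebraic, and $\cG$ is simple. Section \ref{subsec:recollect} lists what we need from \cite{AN24,AN25}. Section \ref{subsec:RTT} gives an RTT presentation of $Y$, and Section \ref{subsec:evaluation} treats products of evaluation modules.

\subsection{Recollections}\label{subsec:recollect}

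Let $P=\C[t,\theta_1,\theta_2]$, with $\theta_1,\theta_2$ odd, and let $P_+$ be its augmentation ideal. We grade $P$ by $\Z^2$:
\be\label{eq:degrees}
\deg t=(1,1),\qquad \deg\theta_1=(1,0),\qquad\deg\theta_2=(0,1).
\ee
The \emph{total degree} of $d=(a,b)$ is $|d|=a+b$. Throughout, parity is total degree modulo $2$. We write $M\lag d\rag$ for the tensor product of $M$ with a line of degree $d$. A triple of variables $u=(z,\eta_1,\eta_2)$ always has the degrees \eqref{eq:degrees}.

Put $\fh=\cg[\theta_1]$. An invariant form identifies $\fh^*$ with $\fh\theta_2$, so that $\fd=T^*\fh=\cg[\theta_1,\theta_2]$ and $\fd[t]=\cg\otimes P$. Yang's $r$-matrix of $\fd$ is
\be
\gamma=C\,\frac{(\theta_1-\theta_1')(\theta_2-\theta_2')}{t-t'}=\gamma_1+\gamma_2,\qquad C=\sum_a I^a\otimes I_a\in\cg\otimes\cg .
\ee
Here primes refer to the second tensor factor, and $\gamma_1,\gamma_2$ are the components in $\fh^*\otimes\fh$ and $\fh\otimes\fh^*$. Both are divisible by $\theta_1-\theta_1'$.

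Let $Y$ be the Hopf superalgebra $Y^\circ_\hbar(\fd)$ at $\hbar=1$. It has the following properties \cite[Sections 2.1, 2.2, 3.1 and 4.3]{AN25}. An overall sign is absorbed in $C$, and $\Delta_0(x)=x\otimes1+1\otimes x$.
\begin{itemize}
\item[(Y1)] $Y=U(\fh[t])\ltimes S(\fh^*[t])$, where $\fh[t]$ acts on $\fh^*[t]$ by the coadjoint action modulo $S^{\geq2}$. The algebra is $\Z^2$-graded. It is filtered by the degree in $t$, with associated graded algebra $U(\fd[t])$.
\item[(Y2)] Let $J$ be the ideal generated by $\fh^*[t]$. For $\varphi\in\fh^*[t]$, we have $\Delta(\varphi)-\Delta_0(\varphi)\in J\otimes J$. For $x\in\fh[t]$, we have $\Delta(x)-\Delta_0(x)\equiv\pm[\gamma_2,\Delta_0(x)]$ modulo $Y\otimes J^2$.
\item[(Y3)] The spectral $R$-matrix is $R(z)=e^{\gamma_1(z)}e^{\gamma_2(z)}$. Here $\gamma_i(z)$ is obtained by replacing $t$ with $t+z$ and expanding in $z^{-1}$. It satisfies the Yang--Baxter equation and
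\be\label{eq:cabling}
(\Delta\otimes1)R(z)=R^{13}(z)R^{23}(z),\qquad(1\otimes\Delta)R(z)=R^{13}(z)R^{12}(z).
\ee
\end{itemize}
Since $Y$ is non-negatively graded with $Y_0=U(\cg)$, the simple objects of $Y\Mod_{\cG}$ are the $V_\lambda\lag d\rag$.

\subsection{An RTT presentation}\label{subsec:RTT}

For $V\in\Rep(\cG)$, let $V_u=V\otimes\C[u]$, on which $xf\in\cg\otimes P$ acts by $x\otimes f(u)$. As $\eta_2^2=0$, a product of two elements of $\fh^*[t]$ acts by zero. Hence $V_u$ is a $Y$-module by (Y1). We call it an \emph{evaluation module}. The corrections in (Y2) vanish when both factors are evaluated at the same $u$, so
\be\label{eq:evmonoidal}
V_u\otimes_{\C[u]}W_u=(V\otimes W)_u .
\ee
On $V_{(0,\eta)}\otimes W_{u'}$ both exponents in (Y3) are divisible by $\eta_1-\eta_1'$, which squares to zero. Therefore $R(z)$ acts there by $\mathsf R(u-u')$, where
\be\label{eq:Rexplicit}
\mathsf R(u)=1+C\,\frac{\eta_1\eta_2}{z}.
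\ee

\begin{Def}\label{Def:RTT}
Let $\mathsf Y$ be the superalgebra generated by the coefficients of even series
\[
L_V(u)\in1+z^{-1}\,\End(V)\otimes\mathsf Y[\eta_1,\eta_2][\![z^{-1}]\!],\qquad V\in\Rep(\cG).
\]
The relations are that $L_V$ is natural in $V$, that $L_{V\otimes W}(u)=L^1_V(u)L^2_W(u)$, and that
\be\label{eq:RTT}
\mathsf R^{12}(u-u')L^1_V(u)L^2_W(u')=L^2_W(u')L^1_V(u)\mathsf R^{12}(u-u').
\ee
It is graded so that $L_V(u)$ has degree zero.
\end{Def}

The first two relations say that the entries of all the $L_V(u)$ commute for fixed $u$ and form a point of the formal group of $\cG$. We can therefore define elements $x[f]\in\mathsf Y$, linear in $x\in\cg$ and $f\in P$, by
\be\label{eq:logL}
\log L(u)=\sum_aI^a\otimes I_a\Big[\frac{(\eta_1-\theta_1)(\eta_2-\theta_2)}{z-t}\Big].
\ee
For homogeneous $f$, the element $x[f]$ has the degree of $f$.

\begin{Prop}\label{Prop:RTT}
Evaluating the first leg of $R(z)$ on $V_{(0,\eta)}$ defines an isomorphism of graded algebras $\mathsf Y\to Y$. Under it, $(1\otimes\Delta)L=L^{13}L^{12}$.
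\end{Prop}

\begin{proof}
The relations and the coproduct formula follow from (Y3), \eqref{eq:evmonoidal} and \eqref{eq:Rexplicit}. Consider a term of $R(z)$ that has $m$ factors $\gamma_i(z)$. Its coefficient of $z^{-k-1}$ has $t$-degree at most $k+1-m$. So for a monomial $f$, the image of $x[f]$ is $xf$ plus terms of lower $t$-degree. By (Y1), the ordered monomials in the $x[f]$, with no repeated odd factor, map to a basis of $Y$.

It remains to see that these monomials span $\mathsf Y$. Filter $\mathsf Y$ by giving the coefficients $L^{(k)}$ of $z^{-k}$ degree $k$. Multiplying \eqref{eq:RTT} by $z-z'$ shows that $[L^{(k+1)},L^{(l)}]-[L^{(k)},L^{(l+1)}]$ has degree at most $k+l$. Since $L^{(0)}=1$, the commutator $[L^{(k)},L^{(l)}]$ has degree at most $k+l-1$. The associated graded algebra is thus supercommutative, and by \eqref{eq:logL} it is generated by the $x[f]$.
\end{proof}

From now on we identify $\mathsf Y$ with $Y$. In particular $x[1]=x$.

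\subsection{Products of evaluation modules}\label{subsec:evaluation}

A \emph{truncation} of a graded module is its quotient by the part of total degree greater than some integer.

\begin{Lem}\label{Lem:subquotient}
Every object of $Y\Mod_{\cG}$ is a subquotient of a finite direct sum of shifted truncations of tensor products of evaluation modules.
\end{Lem}

\begin{proof}
Every object is a quotient of a sum of shifted truncations of modules $I=Y\otimes_{U(\cg)}V$. Let $W$ be the adjoint representation. The coevaluation maps of $W$ give $Y$-linear maps
\be
I\longrightarrow W_{u_1}\otimes\cdots\otimes W_{u_n}\otimes(W^*)^{\otimes n}\otimes V ,\qquad n\geq0 .
\ee
The last factors are evaluation modules truncated at degree zero. For a monomial $f\in P_+$, the element $x[f]$ acts on the target by $\sum_ax^{(a)}f(u_a)$, up to terms of lower degree in the $z_a$. So the leading terms of our maps are the maps
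\be
U(\cg\otimes P_+)\otimes V\longrightarrow(\End(W)\otimes P)^{\otimes n}\otimes V .
\ee
These are jointly injective, because an enveloping superalgebra in characteristic zero acts faithfully on the tensor powers of a faithful representation. The original maps are therefore jointly injective. A truncation of $I$ is finite-dimensional, so finitely many of them suffice to embed it.
\end{proof}

\begin{Lem}\label{Lem:top}
Let $h$ lie in the Cartan subalgebra $\ct\subset\cg$. On the highest weight space $\C[u_1,\dots,u_n]$ of $(V_{\lambda_1})_{u_1}\otimes\cdots\otimes(V_{\lambda_n})_{u_n}$, the element $h[f]$ acts by $\sum_a\lambda_a(h)f(u_a)$.
\end{Lem}

\begin{proof}
Write $\mathsf R(u-u_a)=1+C\kappa_a$, so that $\kappa_a^2=0$. Use $C$ to regard $\lambda_a$ as an element of $\ct$. The diagonal matrix element of $L(u)$ on the highest weight vector is
\[
\prod_a(1+\lambda_a\kappa_a)=\exp\Big(\sum_a\lambda_a\kappa_a\Big).
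\]
On the other hand, the components of $\log L(u)$ commute. A monomial of weight zero in them that involves a root component contains a factor of positive weight, so it kills the highest weight vector. The same matrix element is therefore the exponential of the Cartan part of \eqref{eq:logL}. Comparing logarithms gives the claim.
\end{proof}

\section{'t Hooft lines}\label{sec:thooft}

In this section $G$ is any connected reductive group, $T$ is a maximal torus, and $r=\dim T$. Section \ref{subsec:Hecke} defines the objects $\CS_\lambda$, and Section \ref{subsec:Hodge} describes them by Hodge theory. We compute their convolutions in Section \ref{subsec:convolution} and bound their extensions in Section \ref{subsec:orbit}.

\subsection{The Hecke category}\label{subsec:Hecke}

\subsubsection{Conventions}

The superscheme $X^\theta$ has underlying space $X$ and structure sheaf $\Omega_X^\bullet$. A complex on $X^\theta$ has an \emph{underlying complex} of $\sO_X$-modules. Let $\mathsf T=\mathbb G_m^2$ act on $\CK[\theta]$ with $\deg t=(1,1)$ and $\deg\theta=(1,0)$. We set
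\be
\CD_G=D^b\mathrm{Coh}^{G(\CO)^\theta\rtimes\mathsf T}(\Gr^\theta),
\ee
with the parity rule of Section \ref{subsec:recollect}. As usual, this is a colimit over invariant closed subschemes of finite type. The action of $\mathsf T$ records loop weight and form degree.

Let $\BL$ be a line of loop weight $0$, form degree $1$ and cohomological degree $1$. Its total parity is even. We formally adjoin an even square root $\BL^{1/2}$, as one does for the Tate twist.

\begin{Rem}\label{Rem:dictionary}
Over $G(\CO)\backslash\Gr$, consider the complex $\CE=[\fg(\CO)\oplus\mathrm{Ad}_g\fg(\CO)\to\fg(\CK)]$ in degrees $0,1$. Its total space is $\CR_{G,\fg}/G(\CO)$, and the total space of $\Pi\CE[1]$ is $G(\CO)^\theta\backslash\Gr^\theta$. The two convolution diagrams are related in the same way. Shifting cohomological degree and parity by the scaling weight is a symmetric monoidal operation, and it turns one picture into the other. This is the standard Koszul regrading. It matches $\CS_\lambda$ with the simple object of $\mathcal{KP}_{G,\fg}$ of magnetic charge $\lambda$ and electric charge $0$. We read the conjectures of \cite{CW23} through this dictionary. None of the proofs below uses it.
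\end{Rem}

\subsubsection{Intermediate extensions}

We follow \cite{AB10}. Consider a stratified variety whose strata $Z$ have dimensions $2n_Z$ of a fixed parity. For $Z=\Gr_\lambda$ we write $n_\lambda=\lag\rho,\lambda\rag$. We use two conditions on a complex $\CF$:
\begin{itemize}
\item[$(*_Z)$] $\CH^i(\CF)$ vanishes near $Z$ for $i\geq-n_Z$;
\item[$(!_Z)$] the local cohomology sheaf $\CH^i_Z(\CF)$ vanishes for $i\leq-n_Z$.
\end{itemize}
Their \emph{weak} forms omit the case $i=-n_Z$. All four conditions depend only on the underlying complex.

\begin{Lem}\label{Lem:gap}
Suppose that $\CF$ satisfies weak $(*_Z)$ and $\CG$ satisfies weak $(!_Z)$. If $s\in\{0,1,2\}$ of these two conditions hold in the strong form, then $R\Hom(\CF,R\Gamma_Z\CG)$ lies in degrees $\geq s$.
\end{Lem}

\begin{proof}
This complex can be computed near $Z$. There it is of the form $R\Hom(D^{\leq a},D^{\geq a+s})$.
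\end{proof}

Let $Z$ be a stratum, and let $\CE$ be a sheaf on the complement of $\partial Z$ that is supported on $Z$ and placed in degree $-n_Z$. Define $\IC(\CE)$ by Deligne's formula: add the boundary strata in order of decreasing dimension $2n$, applying $\tau_{<-n}Rj_*$ at each step. By the triangle $R\Gamma_{Z'}\to\mathrm{id}\to Rj_*j^*$, this is the unique extension of $\CE$ that satisfies $(*)$ and $(!)$ along all boundary strata $Z'$. The construction is functorial and commutes with passing to underlying complexes. A priori its result is only quasi-coherent.

\begin{Def}
The 't Hooft line of charge $\lambda$ is $\CS_\lambda=\IC(\sO_{\Gr_\lambda^\theta}\otimes\BL^{-n_\lambda})$.
\end{Def}

\subsection{Differential forms on Schubert varieties}\label{subsec:Hodge}

For an irreducible variety $X$ of dimension $m$, let $IC^H_X$ be its intersection Hodge module, and put
\be
\IO^p_X=\gr^F_{-p}\mathrm{DR}(IC^H_X)[p-m]\in D^b\mathrm{Coh}(X).
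\ee
We use the following parts of Saito's theory \cite{Sai88,Sai90}; see also \cite{KS21}.
\begin{itemize}
\item[(H1)] $\IO^p_X$ vanishes unless $0\leq p\leq m$, and it equals $\Omega^p$ on the smooth locus. It is compatible with isomorphisms and open embeddings, and it satisfies the K\"unneth formula.
\item[(H2)] $\CH^q(\IO^p_X)=0$ for $p+q>m$. The Grothendieck dual of $\IO^p_X$ is $\IO_X^{m-p}[m]$.
\item[(H3)] There is a spectral sequence $E_1^{p,q}=H^q(X,\IO^p_X)\Rightarrow IH^{p+q}(X)$. It degenerates if $X$ is projective.
\item[(H4)] The functor $\gr^F\mathrm{DR}$ commutes with projective direct images, and the decomposition theorem holds for Hodge modules.
\end{itemize}

\begin{Lem}\label{Lem:weights}
Let $X$ be affine, with a $\mathbb G_m$-action contracting it to a point $0$, so that functions have weights $\geq0$. Then $H^q(X,\IO^p)$ has weights $\geq0$, and $H^q_{\{0\}}(X,\IO^p)$ has weights $\leq0$.
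\end{Lem}

\begin{proof}
The second claim follows from the first by (H2) and local duality. Let $\widetilde X\to X$ be an equivariant projective resolution. By (H4), $H^q(X,\IO^p)$ is an equivariant subquotient of $H^q(\widetilde X,\Omega^p)$.

As in \cite{Tel00}, filter $\widetilde X$ by its Bia\l ynicki-Birula strata $Z$, and let $N$ be the normal bundle of $Z$. The local cohomology of $\Omega^p$ along $Z$ is built from the cohomology on $Z$ of the bundles $\Omega^p_{\widetilde X}|_Z\otimes\det N\otimes S^kN$. On the fixed locus, $N$ has positive weights and $\Omega^1_Z$ has non-negative weights. So these bundles have non-negative weights there. Since $Z$ is an attracting affine bundle over its fixed locus, their cohomology has non-negative weights as well.
\end{proof}

\begin{Prop}\label{Prop:Hodge}
For all $\lambda$ and $p$, we have $\IO^p_{\oGr_\lambda}[n_\lambda]=\IC(\Omega^p_{\Gr_\lambda}[n_\lambda])$. In particular, $\CS_\lambda$ is coherent, and its underlying complex is $\bigoplus_p\IO^p_{\oGr_\lambda}\otimes\BL^{-n_\lambda}$.
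\end{Prop}

\begin{proof}
We verify $(*)$ and $(!)$ along $\Gr_\mu$ by descending induction on $\mu<\lambda$. By homogeneity it suffices to work near $t^\mu$. There $\oGr_\lambda$ is the product of an affine space with the transversal slice $X$. The slice is affine of dimension $2n$, where $n=n_\lambda-n_\mu>0$. Loop rotation contracts it to $0=t^\mu$, and its open stratum carries a symplectic form $\omega$ of positive weight \cite{KWWY14}. By (H1) and (H2), both conditions follow from
\be\label{eq:vanishing}
H^q(X,\IO^p)=0\qquad\text{for all }q\geq n\text{ and all }p.
\ee
This holds for $p+q>2n$ by (H2).

Suppose that $p+q<2n$, so that $p<n\leq q$. Let $U=X\setminus\{0\}$. By induction, every $\IO^p|_U$ is an intermediate extension. Hence the isomorphism $\omega^{n-p}\colon\Omega^p\to\Omega^{2n-p}$ extends to an isomorphism $\IO^p|_U\to\IO^{2n-p}|_U$ of positive weight. Consider the maps
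\be
H^q(X,\IO^p)\longrightarrow H^q(U,\IO^p)\xrightarrow{\ \omega^{n-p}\ }H^q(U,\IO^{2n-p})\longrightarrow H^{q+1}_{\{0\}}(X,\IO^{2n-p}).
\ee
The first map is injective: the group $H^q_{\{0\}}(X,\IO^p)$ is dual to $H^{2n-q}(X,\IO^{2n-p})$, which vanishes by (H2). The last map is injective because $H^q(X,\IO^{2n-p})=0$, again by (H2). By Lemma \ref{Lem:weights}, the composite embeds a space of weights $\geq0$ into a space of weights $\leq0$, and it strictly raises weights. So $H^q(X,\IO^p)=0$.

Finally, let $p+q=2n$ with $q\geq n$. In the spectral sequence (H3), every term that maps to $E^{p,q}$, or receives a map from it, is zero by the two cases above. So $H^q(X,\IO^p)$ is a subquotient of $IH^{2n}(X)$. This group vanishes because $X$ is a cone of dimension $2n$.
\end{proof}

Lemma \ref{Lem:gap} now shows that $\Hom(\CS_\lambda,\CS_\mu\lag d\rag[i])=0$ for $i<0$. It also shows that this group vanishes for $i=0$ unless $\lambda=\mu$ and $d=0$, in which case it is $\C$. By \cite[1.3.14]{BBD82}, the extension closure $\CM=\CM_G$ of the objects $\CS_\lambda\lag d\rag$ is therefore an abelian category of finite length. These are its simple objects, and $\Ext^1$ in $\CM$ is computed in $\CD_G$. Every object of $\CM$ satisfies the weak conditions along every orbit.

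\subsection{Convolution}\label{subsec:convolution}

\begin{Prop}\label{Prop:fusion}
If $V_\lambda\otimes V_{\lambda'}=\bigoplus_\nu V_\nu^{\oplus c_\nu}$, then $\CS_\lambda*\CS_{\lambda'}\cong\bigoplus_\nu\CS_\nu^{\oplus c_\nu}$. Consequently, convolution restricts to a biexact monoidal structure on $\CM$.
\end{Prop}

\begin{proof}
Let $\CF=\CS_\lambda*\CS_{\lambda'}$. It is the direct image of $\CS_\lambda\widetilde\boxtimes\CS_{\lambda'}$ from $X^\theta$, where $X=\oGr_\lambda\widetilde\times\oGr_{\lambda'}$.

We first compute the underlying complex. The variety $X$ is locally a product. By Proposition \ref{Prop:Hodge} and the K\"unneth formula, the underlying complex of $\CS_\lambda\widetilde\boxtimes\CS_{\lambda'}$ and the complex $\IO_X^\bullet\otimes\BL^{-n_\lambda-n_{\lambda'}}$ both satisfy $(*)$ and $(!)$ along all boundary strata. They agree on the open stratum, so they are canonically isomorphic. By \cite{MV07}, the direct image of $IC_X^H$ is $\bigoplus_\nu IC^H_{\oGr_\nu}(n_\nu-n_\lambda-n_{\lambda'})^{\oplus c_\nu}$; the multiplicity spaces are Tate because $IH^*(X)$ is. By (H4), $\CF$ and $\bigoplus\CS_\nu^{\oplus c_\nu}$ have isomorphic underlying complexes, graded by form degree. By (H3), the connected group $G(\CO)\rtimes\mathbb G_m$ acts trivially on $H^*(\Gr,\CF)$.

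Next we split $\CF$ in $\CD_G$. Let $Z$ be the union of the orbits of dimension $2n$, and work on the open union of the orbits of dimension $\geq2n$. Let $j$ be the inclusion of the complement of $Z$. The canonical maps
\be
\CH^{-n}_Z(\CF)\longrightarrow\CH^{-n}(\CF),\qquad\tau_{<-n}\CF\longrightarrow\tau_{<-n}Rj_*j^*\CF
\ee
are isomorphisms, as one checks on underlying complexes. The first of them splits the truncation triangle of $\CF$. Descending induction on $n$ gives $\CF\cong\bigoplus_\nu\IC(\CE_\nu\otimes\BL^{-n_\nu})$. Here $\CE_\nu$ is an equivariant sheaf whose underlying graded sheaf is $(\Omega^\bullet_{\Gr_\nu})^{\oplus c_\nu}$.

It remains to identify $\CE_\nu$. Let $E$ be the space of its sections of form degree $0$. It has dimension $c_\nu$, because $\Gr_\nu$ has only constant functions. It is a summand of $H^*(\Gr,\CF)$, so $G(\CO)\rtimes\mathbb G_m$ acts trivially on it. The odd part of $\fg(\CO)[\theta]$ lowers form degree, so it kills $E$. The restriction $\CE'$ of $\CE_\nu$ to the homogeneous superspace $\Gr_\nu^\theta$ is locally free, and $E$ embeds in each of its fibers. We obtain equivariant maps
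\[
\sO_{\Gr_\nu^\theta}\otimes E\hookrightarrow\CE'\twoheadleftarrow\CE_\nu ,
\]
the first of which is locally split. The outer terms are locally free of the same rank over $\sO_{\Gr_\nu}$. So both maps are isomorphisms.
\end{proof}

\subsection{Extensions along a regular orbit}\label{subsec:orbit}

Let $\CM_{\leq\mu}$ and $\CM_{<\mu}$ be the Serre subcategories generated by the $\CS_\nu\lag d\rag$ with $\nu\leq\mu$ and $\nu<\mu$, respectively. Put $\CQ_\mu=\CM_{\leq\mu}/\CM_{<\mu}$.

\begin{Prop}\label{Prop:bound}
The map $\Ext^1_\CM(\CS_\mu,\CS_\mu\lag d\rag)\to\Ext^1_{\CQ_\mu}(\CS_\mu,\CS_\mu\lag d\rag)$ is injective. If $\mu$ is regular, its target has dimension at most $r\dim(P_+)_d$.
\end{Prop}

\begin{proof}
Let $U$ be the complement of the boundary of $\Gr_\mu$. Every object of $\CQ_\mu$ is represented by some $M$ that has no non-zero subobject or quotient in $\CM_{<\mu}$. We claim that such an $M$ equals $\IC(M|_U)$.

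Suppose that $(*)$ fails along $\Gr_\nu$, and take $\nu<\mu$ minimal with this property. Near $\Gr_\nu$ the functor $\CH^{-n_\nu}$ is right exact on $\CM$. It kills all simple objects other than the shifts of $\CS_\nu$, and it takes those to shifts of the simple equivariant sheaf $\sO_{\Gr_\nu^\theta}$. So we get a non-zero map $M\to\CS_\nu\lag e\rag$ away from the boundary of $\Gr_\nu$. By minimality, Lemma \ref{Lem:gap} applies along that boundary with $s=2$, and the map extends. This contradicts the choice of $M$. In the same way, if $(!)$ fails, the left exact functor $\CH^{-n_\nu}_{\Gr_\nu}$ produces a subobject $\CS_\nu\lag e\rag\subset M$. This proves the claim.

It follows that such an $M$ splits whenever $M|_U$ does. Hence both $\Ext^1$ groups embed compatibly in the equivariant group $\Ext^1_{U^\theta}(\sO_Z,\sO_Z\lag d\rag)$, where $Z=\Gr_\mu^\theta$.

The ideal of $Z$ acts on such an extension through a normal vector at $t^\mu$ that is invariant under the stabilizer. If this vector is zero, the extension is one of representations of the stabilizer. For regular $\mu$, the stabilizer is the semidirect product of $T\times\mathsf T$ with a pro-unipotent supergroup. The $T$-invariant part of the Lie superalgebra of the latter is $\ft\otimes\C[\![t]\!][\theta]_+$. It contributes at most one copy of $\ft^*$ for each non-constant monomial $t^k\theta_1^e$, in the degree of that monomial. The $T$-invariant part of the normal space is $\ft\otimes t^{-1}\C[t^{-1},\theta]$. The coordinate dual to $t^{-k-1}\theta^e$ has the degree of $t^k\theta_1^{1-e}\theta_2$. Together these run once through all the monomials of $P_+$.
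\end{proof}

\section{Factorization and the $R$-matrix}\label{sec:factorization}

Section \ref{subsec:braiding} introduces supertranslations and the meromorphic braiding. Section \ref{subsec:semisimple} proves Theorem \ref{Thm:semisimple}. We then construct a fiber functor on $\CM$ in Section \ref{subsec:fiber} and compute the braiding of 't Hooft lines in Section \ref{subsec:Rmatrix}.

\subsection{Moving line operators}\label{subsec:braiding}

\subsubsection{Supertranslations}

Let $A$ be a finite-dimensional connected graded supercommutative algebra, with positive total degrees apart from $A_0=\C$. Let $u=(z,\eta_1,\eta_2)$ be a triple of its elements with degrees \eqref{eq:degrees}. The substitution $t\mapsto t-z-\eta_2\theta$ is an automorphism of $A\otimes\CO[\theta]$ and of $A\otimes\CK[\theta]$. So it acts monoidally on the Hecke category over $A$.

The parameter $\eta_1$ acts through a line bundle. For a line bundle $\CN$ on $X$, put
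\be
\CN^{\eta}=\mathrm{ev}_{\theta=\eta}^*\CN\otimes\mathrm{ev}_{\theta=0}^*\CN^{-1}.
\ee
This is a line bundle on $X^\theta\times\mathrm{Spec}\,A$. If $\CN$ has transition functions $g$, then $\CN^\eta$ has transition functions $1+\eta\,d\log g$. In particular $\CN^\eta\otimes\CN^{\eta'}=\CN^{\eta+\eta'}$.

Let $\CL$ be the relative determinant of the two lattices in the adjoint representation. It is equivariant, translation-invariant, multiplicative under convolution, and factorizable. Hence tensoring with $\CL^{\eta_1}$ is monoidal and commutes with the substitutions above.

We write $M_u$ for the result of applying both operations to $M\otimes A$. Then
\be
(M*N)_u=M_u*_AN_u,\qquad(M_u)_{u'}=M_{u+u'}.
\ee
The ideals $A_{\geq k}$ filter $M_u$, with quotients $A_k\otimes M$. So $M_u\in\CM$ whenever $M\in\CM$. When $A$ is a polynomial superalgebra, $M_u$ means the inverse system over the truncations of $A$.

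\subsubsection{The meromorphic braiding}

We recall the construction of \cite{CW19,CW23}. Consider the Beilinson--Drinfeld Hecke stack of $G^\theta$ over $\BA^1$, whose modifications take place at $z$ and $0$. Placing an object at one of the two points defines monoidal functors $\iota_z$ and $\iota_0$ from $\CD_G$ to its convolution category. For $z\neq0$ the stack is a product, and
\be\label{eq:factorization}
\iota_zM*\iota_0N\cong M\boxtimes N\cong\iota_0N*\iota_zM .
\ee
By coherence, this isomorphism extends over $z=0$ after multiplication by a power of $z$. On the formal neighborhood of $z=0$, the two sides are $M_z*N$ and $N*M_z$, where $M_z=M_{(z,0,0)}$. For $M,N\in\CM$ these have no $z$-torsion. We thus obtain a canonical isomorphism of degree zero
\be
b_{M,N}(z)\colon(M_z*N)[z^{-1}]\longrightarrow(N*M_z)[z^{-1}] .
\ee
It has the following properties:
\begin{itemize}
\item[(B1)] It is natural in $M$ and $N$, and it satisfies both hexagon identities.
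\item[(B2)] It commutes with a simultaneous supertranslation of $M$ and $N$. Translating $M$ alone by $(w,0,0)$ replaces $z$ with $z+w$.
\item[(B3)] Its inverse is the translate of $b_{N,M}(-z)$ by $z$.
\end{itemize}
Indeed, each identity holds for the tautological isomorphism \eqref{eq:factorization}. So it holds up to $z$-torsion, and therefore exactly.

\subsection{The semisimple part}\label{subsec:semisimple}

\begin{proof}[Proof of Theorem \ref{Thm:semisimple}]
By Proposition \ref{Prop:fusion}, $\CS$ is a semisimple monoidal category with the fusion rules of $\cG$. Let $M,N\in\CS$. If $b_{M,N}$ had a pole, its leading coefficient would be a non-zero morphism $M*N\to N*M\lag d\rag$ with $d\neq0$. There is no such morphism. Hence $b_{M,N}$ is regular, and $b_{M,N}(0)$ is a symmetric braiding by (B1) and (B3).

Let $\BH(M)=H^*(\Gr^\theta,M)$. By Proposition \ref{Prop:Hodge} and (H3), $\BH(\CS_\lambda)$ is a sum of $\dim V_\lambda$ powers of $\BL^{1/2}$. So it is an even vector space of loop weight zero.

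Push $\iota_{z_1}M_1*\cdots*\iota_{z_n}M_n$ forward from the Beilinson--Drinfeld Grassmannian to $\BA^n$. The result is a rotation-equivariant coherent complex whose derived fiber at $0$ has weight zero. By the graded Nakayama lemma, it is canonically $\BH(M_1*\cdots*M_n)\otimes\sO_{\BA^n}$. Away from the diagonals, factorization gives isomorphisms
\be
\phi_n(z_1,\dots,z_n)\colon\BH(M_1*\cdots*M_n)\longrightarrow\BH(M_1)\otimes\cdots\otimes\BH(M_n).
\ee
The function $\phi_n$ is invariant under translations and dilations, so $\phi_2$ is constant. By the case $n=2$, the function $\phi_3$ is regular in codimension one, so it is constant too. Restricting $\phi_3$ to the diagonals shows that $\phi_2$ is associative. By construction, $\phi_2$ takes $b(0)$ to the flip.

Thus $\BH$ is a faithful symmetric monoidal functor to vector spaces. The objects of dimension one are invertible, by the fusion rules. By \cite[Proposition 1.20 and Theorem 2.11]{DM82}, $\CS$ is rigid and equivalent to $\Rep(H)$ for an affine group scheme $H$. The category $\CS$ is semisimple and finitely generated, and it has no non-trivial tensor subcategory with finitely many simple objects. So $H$ is a connected reductive group. Finally, every isomorphism between the Grothendieck semirings of two connected reductive groups is induced by an isomorphism of the groups \cite{KLV14}. Hence $H\cong\cG$, with $\CS_\lambda$ corresponding to $V_\lambda$.
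\end{proof}

We write $\CS(V)$ for the object that corresponds to $V\in\Rep(\cG)$.

\subsection{Weights and the fiber functor}\label{subsec:fiber}

The next lemma lets us read all extensions from regular orbits.

\begin{Lem}\label{Lem:reduction}
The group $\Ext^1(\CS_\lambda,\CS_{\lambda'}\lag d\rag)$ is a finite direct sum of groups $\Ext^1(\CS_0,\CS_\nu\lag d\rag)$ with $\nu$ in the coroot lattice. Each of these is a direct summand of $\Ext^1(\CS_\mu,\CS_\mu\lag d\rag)$ for all $\mu$ far enough from the walls. These identifications are compatible with exact monoidal functors.
\end{Lem}

\begin{proof}
By rigidity, $\Ext^1(\CS(V),\CS(W)\lag d\rag)=\Ext^1(\CS_0,\CS(W\otimes V^*)\lag d\rag)$. Only the summands on the neutral component of $\Gr$ contribute. If $\nu$ lies in the coroot lattice, then $V_\nu$ has a non-zero vector of weight zero. So $V_\nu$ occurs in $V_\mu\otimes V_\mu^*$ for all sufficiently regular $\mu$.
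\end{proof}

Together with Proposition \ref{Prop:bound}, this shows that $\Ext^1(\CS_\lambda,\CS_{\lambda'}\lag d\rag)=0$ unless $|d|>0$. Give $\CS_\lambda\lag d\rag$ the weight $|d|$. Then every $M\in\CM$ has a unique decreasing filtration $W_{\geq n}M$ whose $n$-th quotient is semisimple of weight $n$. Morphisms are strict for this filtration, and by Proposition \ref{Prop:fusion} it is multiplicative under convolution. Combined with Theorem \ref{Thm:semisimple}, passing to $\gr^W$ gives an exact faithful monoidal functor
\be
F\colon\CM\longrightarrow\{\text{finite-dimensional $\Z^2$-graded representations of }\cG\}.
\ee
The weight filtration of $M_u$ is $W_{\geq n}(M_u)=\sum_kA_{\geq k}(W_{\geq n-k}M)_u$. So $F(M_u)=A\otimes F(M)$, canonically and monoidally.

Apply $F$ to $b_{M,N}(z)$ and compose with the flip. We obtain natural $\cG$-invariant operators of degree zero
\be
\CR_{M,N}(z)\in\End(FM\otimes FN)[z^{\pm1}].
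\ee

\begin{Lem}\label{Lem:Raxioms}
The operator $\CR_{M,N}(z)$ is a polynomial in $z^{-1}$ with constant term $1$. These operators satisfy \eqref{eq:cabling} and the Yang--Baxter equation.
\end{Lem}

\begin{proof}
By naturality, $\CR_{M,N}$ preserves both weight filtrations. The coefficient of $z^{-k}$ raises the weight by $2k$, so $k\geq0$. The constant term can be computed on $\gr^WM$ and $\gr^WN$. There it is $1$, because the equivalence of Theorem \ref{Thm:semisimple} is symmetric.

The identities \eqref{eq:cabling} are the hexagons. For the Yang--Baxter equation, apply the naturality of $\CR_{-,M_3}(z)$ to a regular multiple $w^kb_{M_1,M_2}(w)$. By (B2) and \eqref{eq:cabling}, this gives
\[
\CR^{12}(w)\CR^{13}(z+w)\CR^{23}(z)=\CR^{23}(z)\CR^{13}(z+w)\CR^{12}(w).\qedhere
\]
\end{proof}

\subsection{The $R$-matrix of 't Hooft lines}\label{subsec:Rmatrix}

From now on $G$ is simple.

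\begin{Prop}\label{Prop:Rmatrix}
There is a constant $c\neq0$ such that, for all $V,W\in\Rep(\cG)$,
\be
\CR_{\CS(V)_{(0,\eta)},\,\CS(W)_{(0,\eta')}}(z)=1+c\,C\,\frac{(\eta_1-\eta_1')(\eta_2-\eta_2')}{z}.
\ee
\end{Prop}

\begin{proof}
By (B2) we may take $\eta'=0$. The only monomials of degree zero in $z^{\pm1},\eta_1,\eta_2$ are $1$ and $\eta_1\eta_2/z$. So the operator equals $1+C'_{V,W}\eta_1\eta_2/z$, where $C'_{V,W}$ is natural and $\cG$-invariant. By \eqref{eq:cabling}, $C'$ satisfies the Leibniz rule in each argument. It is therefore given by an invariant element of $\cg\otimes\cg$, that is, $C'=cC$.

To prove $c\neq0$ we exhibit a pole. Fix $\lambda\neq0$, and let
\[
M=(\CS_\lambda)_{(0,0,\eta_2)},\qquad N=(\CS_\lambda)_{(0,\eta_1,0)}.
\]
If $c=0$, then $b_{M,N}$ is regular, because $F$ is exact and faithful.

Let $X\to\BA^1$ be the orbit of $(t-z)^\lambda t^\lambda$ in the Beilinson--Drinfeld Grassmannian of $G$. It is smooth, with general fiber $\Gr_\lambda\times\Gr_\lambda$ and special fiber $\Gr_{2\lambda}$. The convolution maps for both orders of the two points are isomorphisms over $X$. Let $\CN_1$ and $\CN_2$ be the determinant lines of the modification at $0$, performed first and second respectively.

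Factorization identifies $\CN_1$ and $\CN_2$ over $z\neq0$. Locally the identification is $z^k$ times a unit. It is rotation-equivariant, so $\pm k$ is the difference of the loop weights of $\CN_1$ and $\CN_2$ at $t^{2\lambda}$. Up to a fixed sign, the weight of $\CL$ at $t^\lambda$ is $Q(\lambda)=\sum_{\alpha>0}\lag\alpha,\lambda\rag^2$. Hence
\be
\pm k=\big(Q(2\lambda)-Q(\lambda)\big)-Q(\lambda)=2Q(\lambda)\neq0 .
\ee

Now apply $(-)^\theta$. The base becomes $(\BA^1)^\theta$, with universal point $z+\eta_2\theta$, so that $\eta_2=\pm dz$. Over $X^\theta$, the source and target of $b_{M,N}$ are shifts of $\CN_2^{\eta_1}$ and $\CN_1^{\eta_1}$. Locally, the isomorphism between them is
\[
1+\eta_1\,d\log(z^{\pm k}\cdot\text{unit}).
\]
Its polar part is $\pm k\,\eta_1\eta_2/z\neq0$.
\end{proof}

We rescale $\eta_1$ in the definition of $M_u$ so that $c=1$. The braiding of 't Hooft lines is then the matrix $\mathsf R$ of \eqref{eq:Rexplicit}.

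\section{The equivalence}\label{sec:equivalence}

We define $\Psi$ in Section \ref{subsec:functor} and show in Section \ref{subsec:ext} that it detects extensions. Theorem \ref{Thm:main} follows in Section \ref{subsec:proof}.

\subsection{The functor}\label{subsec:functor}

For $M\in\CM$ and $V\in\Rep(\cG)$, put
\be\label{eq:Loperator}
L_V(u)=\CR_{\CS(V)_{(0,\eta)},\,M}(z)\in\End(V)\otimes\End(FM)[\eta_1,\eta_2][z^{-1}].
\ee
By Lemma \ref{Lem:Raxioms} and Proposition \ref{Prop:Rmatrix}, these operators satisfy the relations of Definition \ref{Def:RTT}. By Proposition \ref{Prop:RTT}, they make $FM$ into a graded $Y$-module, which we call $\Psi(M)$.

The elements $x[1]$ have degree zero, so their action can be computed on $\gr^WM$. By Proposition \ref{Prop:Rmatrix}, it is the given action of $\cg$. The second identity in \eqref{eq:cabling} shows that $F(M*N)=FM\otimes FN$ as $Y$-modules. We have thus defined an exact faithful monoidal functor
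\be\label{eq:Psi}
\Psi\colon\CM\longrightarrow Y\Mod_{\cG},\qquad\Psi(\CS(V)_u)=V_u .
\ee
It induces a bijection on isomorphism classes of simple objects.

\subsection{Extensions}\label{subsec:ext}

\begin{Prop}\label{Prop:injective}
The functor $\Psi$ is injective on $\Ext^1$ between simple objects.
\end{Prop}

\begin{proof}
Fix $d$ with $|d|>0$. Choose dominant coweights $\lambda_1,\dots,\lambda_r$ that are positive multiples of the fundamental coweights, and let $\mu=n(\lambda_1+\cdots+\lambda_r)$. By Lemma \ref{Lem:reduction}, it suffices to treat $\Ext^1(\CS_\mu,\CS_\mu\lag d\rag)$ for all $n\geq|d|$.

Let $F_\mu(M)$ be the $\mu$-weight space of $FM$. This is an exact faithful functor on $\CQ_\mu$. Let $B$ be the graded algebra of its natural endomorphisms that supercommute with grading shifts. By Tannakian reconstruction, $\CQ_\mu$ is the category of finite-dimensional continuous graded $B$-modules. The weight filtration shows that $B=\C\oplus B_+$, where $B_+$ has positive total degrees.

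For $h\in\ct$ and $f\in P$, the operator $h[f]$ defines an element of $B$. Its action on an extension gives a linear map
\be
\beta\colon\Ext^1_{\CQ_\mu}(\CS_\mu,\CS_\mu\lag d\rag)\longrightarrow(\ct\otimes P_d)^* .
\ee
We claim that $\beta$ is surjective.

Let $A=\C[u_{ia}\mid1\leq i\leq r,\ 1\leq a\leq n]$. Let $M$ be the convolution of all the $(\CS_{\lambda_i})_{u_{ia}}$, in lexicographic order. Then $F_\mu(M)=A$. The algebra $B$ acts $A$-linearly on it, so it acts through a homomorphism $\chi\colon B\to A$.

Exchanging $u_{ia}$ and $u_{i,a+1}$ gives another product $M'$. A regular multiple of the braiding is a morphism $M\to M'$. By Proposition \ref{Prop:Rmatrix}, it acts on $F_\mu$ by a non-zero-divisor of $A$. So $M$ and $M'$ have the same character $\chi$. It follows that $\chi$ takes values in the ring of invariants $\Lambda=A^{S_n\times\cdots\times S_n}$.

In total degrees $\leq n$, the ring $\Lambda$ is free supercommutative on the power sums
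\be
p_{i,f}=\sum_af(u_{ia}),\qquad f\text{ a monomial of }P_+ .
\ee
Indeed, in these degrees the products of power sums are triangular with respect to the basis of orbit sums. By Lemma \ref{Lem:top} and \eqref{eq:Psi}, we have $\chi(h[f])=\sum_i\lambda_i(h)p_{i,f}$. Hence the composite
\be
\ct\otimes P_d\longrightarrow(B_+/B_+^2)_d\longrightarrow(\Lambda_+/\Lambda_+^2)_d
\ee
is an isomorphism. Every linear form on the last space defines a two-dimensional continuous $B$-module, that is, an extension in $\CQ_\mu$. This proves the claim.

By Proposition \ref{Prop:bound}, the dimension of the source of $\beta$ is at most that of its target. So $\beta$ is bijective. Now suppose that an extension of $\CS_\mu$ by $\CS_\mu\lag d\rag$ splits after applying $\Psi$. Then all $h[f]$ with $f\in P_d$ act on it by zero. Hence it splits in $\CQ_\mu$, and by Proposition \ref{Prop:bound} it splits in $\CM$.
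\end{proof}

\subsection{Proof of the main theorem}\label{subsec:proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
The category $\CM$ is abelian by Section \ref{subsec:Hodge} and monoidal by Proposition \ref{Prop:fusion}. Between simple objects, $\Psi$ is bijective on $\Hom$ and injective on $\Ext^1$. By induction on length and the five lemma, the same holds between all objects. So $\Psi$ is fully faithful.

Its essential image contains all simple objects, so every simple submodule of $\Psi(M)$ comes from a subobject of $M$. By induction on length, the image is closed under subobjects and quotients. By \eqref{eq:Psi}, it contains the shifted truncations of products of evaluation modules. Lemma \ref{Lem:subquotient} shows that $\Psi$ is essentially surjective. This proves the first statement.

If $M=\CS(V)_u$, then $\CR_{M,N}(z)$ equals the action of $R(z)$, by \eqref{eq:Loperator}, (B2) and Proposition \ref{Prop:RTT}. Both operators are natural and satisfy \eqref{eq:cabling}. So they agree whenever $M$ is a subquotient of a sum of shifted products of such objects. By the first statement and Lemma \ref{Lem:subquotient}, this covers every $M$.
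\end{proof}

As an application, we determine all extensions between 't Hooft lines.

\begin{Cor}
For simple $G$,
\be
\Ext^1_{\CD_G}(\CS_\lambda,\CS_\mu\lag d\rag)\cong
\begin{cases}
\Hom_{\cG}(\cg\otimes V_\lambda,V_\mu)&\text{if }d\in\{(1,0),(0,1),(1,1)\},\\
0&\text{otherwise.}
\end{cases}
\ee
\end{Cor}

\begin{proof}
An extension of two simple modules is killed by $Y_+^2$, where $Y_+$ is the part of positive degree. By (Y1), $Y/Y_+^2$ agrees with the corresponding quotient of $U(\cg\otimes P)$. The abelianization of $\cg\otimes P_+$ is $\cg\theta_1\oplus\cg\theta_2\oplus\cg t$.
\end{proof}

\appendix

\section{Notations}

\begin{itemize}
\item $G$ is reductive in Section \ref{sec:thooft} and Sections \ref{subsec:braiding}--\ref{subsec:fiber}, and simple elsewhere after the introduction. Its Langlands dual is $\cG$, and $C$ is the Casimir tensor of $\cg$.
\item $P=\C[t,\theta_1,\theta_2]$ is graded by \eqref{eq:degrees}, and $\lag d\rag$ is the grading shift.
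\item $Y$ is the cotangent Yangian of $\fd=\cg[\theta_1,\theta_2]$, and $R(z)$ is its spectral $R$-matrix. The RTT generators $x[f]$ and the evaluation modules $V_u$ are defined in Section \ref{subsec:RTT}.
\item $X^\theta$ is the odd tangent bundle of $X$, and $\CD_G$ is the graded Hecke category of $G^\theta$.
\item $\CS_\lambda$ is the 't Hooft line of charge $\lambda$. The category $\CS$ consists of their sums, and $\CM=\CM_G$ of the iterated extensions of their shifts.
\item $M_u$ is the supertranslate of $M$, and $b_{M,N}(z)$ is the meromorphic braiding. Its image under the fiber functor $F$, composed with the flip, is $\CR_{M,N}(z)$.
\end{itemize}

\end{document}
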